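# Fully Dynamic Distance Sensitivity Oracles in Nearly Quadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A distance sensitivity oracle (DSO) takes two vertices and a failed edge or vertex, and returns the length of the shortest path that avoids the failure. Chi, Duan, Wang and Xie showed how to maintain a DSO of an undirected graph in $\tilde O(n^2)$ time per edge insertion. Their structure supports deletions only when these are known in advance.

We give a fully dynamic DSO. It works for directed graphs with nonnegative real weights, under online insertions and deletions of vertices together with all their edges. It is randomized, and has $\tilde O(n^2)$ amortized update time and $O(1)$ query time. Up to polylogarithmic factors this matches the bound of Demetrescu and Italiano for all-pairs shortest paths without failures, although one update can change $\Theta(n^3)$ replacement distances.

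## 1 Introduction

Let $G$ be a weighted graph with $n$ vertices and $m$ edges. A *distance sensitivity oracle* (DSO) answers queries $(u,v,x)$, where $x$ is an edge or a vertex, with the distance from $u$ to $v$ in $G-x$. It thus handles a temporary failure in a fixed network. A *fully dynamic* structure handles permanent changes to the network. The following results are known for real weights.

- A static DSO can have $\tilde O(n^2)$ space and $O(1)$ query time [7], and can be built in $\tilde O(mn)$ time [4]. Here $\tilde O$ hides polylogarithmic factors.
- Without failures, all-pairs shortest paths (APSP) can be maintained in $\tilde O(n^2)$ amortized time per update [6, 17].
- Chi, Duan, Wang and Xie [5] maintain a DSO of an undirected graph under edge insertions in $\tilde O(n^2)$ time per insertion. A reduction of Peng and Rubinstein [14] adds deletions that are known in advance. This offline DSO is the main tool in their $\tilde O(n^3)$-time algorithm for 3-fault replacement paths.

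Chi et al. remark that a fully dynamic DSO may be difficult to obtain, and they design their algorithm to avoid needing one. We know of only two earlier ways to handle online deletions with real weights. One is to rebuild the oracle after each deletion. This takes at least the time of APSP, whose known bounds remain far above quadratic [2]. The other is to spend $\tilde O(m)$ time on each query. We show that queries with a failure cost only a polylogarithmic factor more than dynamic APSP.

A *vertex update* inserts or deletes a vertex with all its edges. Two vertex updates simulate any edge update.

**Theorem 1.1.** *Let $G$ be an initially empty directed graph with nonnegative real weights. Suppose it undergoes $T\le\mathrm{poly}(n)$ vertex updates and never has more than $n$ vertices. A randomized data structure processes the updates online in $\tilde O(Tn^2)$ total time. After each update it answers DSO queries, for a failed edge or vertex, in $O(1)$ time. With high probability the time bound holds and all answers are exact, even if updates depend on earlier answers.*

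A nonempty initial graph can be inserted in $\tilde O(n^3)$ time. One update can change $\Omega(n^2)$ distances, so the update time is nearly optimal among structures that store the distance matrix, as ours does.

**Corollary 1.2.** *Within the same bounds one can maintain, for all pairs $(u,v)$, the length of the second shortest simple $u$-$v$ path and the largest $u$-$v$ distance that one edge failure can cause.*

Theorem 1.1 extends the oracle of [5] to online deletions, directed graphs and vertex updates. Unlike that oracle, ours is randomized and amortized. Its working space is $\tilde O(n^3)$, as in [6], although queries read only a table of size $\tilde O(n^2)$. Each query has one failure.

**Other related work.** Harada and Terao [11] recently solved directed 3-fault replacement paths in $O(n^3\log n)$ time. That is a static problem, in which all failure sets are available at the start. Static oracles for several failures appear in [8, 9, 10]. Dynamic APSP with worst-case update time is studied in [1, 12, 15], and we use the idea from those papers of passing congested vertices down through layers.

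**Organization.** Section 2 reduces a DSO to a matrix of detours, and Section 3 outlines how we maintain it. Section 4 proves the structural lemma behind the time bound. Section 5 gives a decremental DSO, which Section 6 makes fully dynamic.

## 2 Preliminaries

### 2.1 Notations and Assumptions

We write $\pi_H(u,v)$ for the shortest $u$-$v$ path in $H$, and $uv$ for $\pi_G(u,v)$. Pairs with no $u$-$v$ path are ignored. A walk $P$ has length $|P|$ and $\|P\|$ edges. Subpaths are written $P[a,b]$, and $\circ$ is concatenation. An edge $e$ goes from $e^-$ to $e^+$. On a given shortest path, $z\oplus i$ and $z\ominus i$ are the vertices $i$ steps after and before $z$. Weights are only added, subtracted and compared.

It suffices to treat edge failures. For vertex failures, split each vertex into two copies joined by an edge of weight zero. For undirected graphs, use two opposite arcs per edge. If $e\in uv$, then a shortest $u$-$v$ path avoiding $e$ has no use for the opposite arc, because $ue^-$ is intact.

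A *replacement path* is a shortest path in $H$ or $H-e$, where $H$ is a version of one of the graphs we maintain. These graphs depend only on the update sequence. We assume that weights are positive and generic in the following sense.

> **(G)** If replacement paths satisfy $|P_1|+|P_2|=|P_3|+|P_4|$, then every edge is used equally often on the two sides.

Paths with no edges are allowed in (G). Hence shortest paths in $H-e$ are unique, and a replacement path is determined by its endpoints and its length.

**Lemma 2.1.** *For a fixed update sequence, (G) can be ensured with high probability.*

*Proof.* We use the isolation argument of [13]. Give each inserted edge $f$ the weight $(w(f),r(f))$, with $r(f)$ uniform in $\{1,\dots,n^A\}$ for a large constant $A$. Compare weights lexicographically, and report first coordinates.

Fix four graphs with pairs of endpoints, an edge $f$, and $r$ on all other edges. The second coordinate of each of the four distances is piecewise linear in $r(f)$, with at most one breakpoint. Away from the breakpoint, its slope is the number of times each shortest path uses $f$. So $f$ violates (G) only at one of at most four breakpoints, or at a zero of the signed sum on one of at most five pieces of nonzero slope. This has probability at most $9n^{-A}$. A union bound finishes the proof. ∎

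Under (G), our answers are correct whatever the other random choices are. An adaptive adversary therefore produces the sequence it would produce against an exact oracle, unless (G) fails for that sequence. So we may treat the update sequence as fixed.

### 2.2 Replacement Paths

The *excess* of a $u$-$v$ walk $P$ is $\mathrm{ex}(P)=|P|-|uv|$. Let $\gamma(u,v,e)$ be the excess of $\pi_{G-e}(u,v)$, or $\infty$ if this path does not exist.

A *detour* from $u$ to $v$ is a path $\pi_{G-e}(u,v)$, with $e\in uv$, that shares no edge and no internal vertex with $uv$. A pair has at most one detour, since each of two detours would avoid the failed edge of the other. We call it $D(u,v)$ and put $\delta(u,v)=\mathrm{ex}(D(u,v))$. If there is none, $\delta(u,v)=\infty$. By (G), different detours of $G$ have different excesses.

The following decomposition is standard.

**Lemma 2.2.** *Let $e\in uv$. If $\pi_{G-e}(u,v)$ exists, it equals $ua\circ D(a,b)\circ bv$ for some $a,b$ with $e\in ab\subseteq uv$. Moreover,*
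$$\gamma(u,v,e)=\min\{\delta(a,b): e\in ab\subseteq uv\}.$$

*Proof.* Let $a$ be the last vertex of the replacement path that lies on $ue^-$. Let $b$ be its first later vertex on $e^+v$. By uniqueness, the parts before $a$ and after $b$ are $ua$ and $bv$. The part between them is a detour. Conversely, every walk $ua\circ D(a,b)\circ bv$ with $e\in ab\subseteq uv$ avoids $e$. ∎

We need two more facts. An internal vertex $c$ of $Q=D(u,v)$ is not on $uv$, so $|uc|+|cv|>|uv|$. Therefore
$$\mathrm{ex}(Q[u,c])+\mathrm{ex}(Q[c,v])<\mathrm{ex}(Q).\tag{1}$$

Next, let $\rho(u,v)=\max_e|\pi_{G-e}(u,v)|$. This value never decreases when vertices are deleted. If $D(u,v)$ exists, then $\rho(u,v)=|D(u,v)|$, because the detour avoids every edge of $uv$.

### 2.3 DSOs

**Theorem 2.3** (Demetrescu and Italiano [6]). *In an initially empty directed graph with nonnegative real weights and at most $n$ vertices, all shortest paths can be maintained under $T$ vertex updates in $O(Tn^2\log^3n)$ total time and $\tilde O(n^3)$ space.*

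Their structure stores each path by its two maximal subpaths, so its length, first edge and last edge are available in constant time. By doubling, we obtain in $\tilde O(n^2)$ time all values $\|uv\|$ and all jumps by $2^i$ or $2^i-1$ steps from either end of $uv$. We call this information the *shortest path tables*.

Next we use a dyadic table in the style of [4, 7]. Suppose $2^i+2^j\le\|uv\|+1$. Let $M_{i,j}(u,v)$ be the minimum of $\delta(a,b)$ over $a$ among the first $2^i$ vertices and $b$ among the last $2^j$ vertices of $uv$. Each cell also stores the minimizing pair.

**Lemma 2.4.** *Given the shortest path tables and the excess and first edge of each detour, we can build a DSO in $\tilde O(n^2)$ time. It returns the length and the first edge of any $\pi_{G-e}(u,v)$ in $O(1)$ time.*

*Proof.* We have $M_{0,0}=\delta$. For $i>0$,
$$M_{i,j}(u,v)=\min\{M_{i-1,j}(u,v),\,M_{i-1,j}(u\oplus2^{i-1},v)\},$$
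and there is a symmetric recurrence in $j$.

A query first tests whether $e\in uv$ by comparing distances. If so, take the largest $i,j$ with $2^i\le\|ue^-\|+1$ and $2^j\le\|e^+v\|+1$. By Lemma 2.2, $\gamma(u,v,e)$ is the minimum of the four cells $M_{i,j}(u',v')$ with
$$u'\in\{u,\ e^-\ominus(2^i-1)\},\qquad v'\in\{v,\ e^+\oplus(2^j-1)\}.$$
The minimizing pair determines the path. ∎

## 3 Technical Overview

By Lemma 2.4, it suffices to recompute the detours after each update. The main case is a graph that only loses vertices.

**Finding a detour.** We find detours in increasing order of excess, an order also used by Suurballe and Tarjan [16] for disjoint paths from one source. By (1), both halves of the next detour are already known. We only need an edge $e$ for which it is the replacement path, and one of its internal vertices. Random priorities give each pair $O(\log n)$ candidates for $e$. They play the role of the bottleneck search in [4]. The difficulty is to find an internal vertex without trying all $n$.

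**Hints.** We store some paths into and out of a set of *hubs*. Two stored paths that meet at $c$ give their outer endpoints a *hint*: try $c$ when the search reaches their total length. A hint shorter than $\rho(u,v)$ is never needed again, because $\rho(u,v)$ only grows. So unsuccessful hints can be charged to their creation.

Storing a path costs $\tilde O(n)$ time, so a deletion should destroy only $\tilde O(n)$ stored paths. Each vertex has a price that grows exponentially with its use, and it becomes a hub of the next level with a corresponding probability. Paths through it are then left to that level. This combines the layers of [12, 15] with multiplicative weights and randomized rounding, as used for online set cover [3].

**Too many halves.** One pair $(u,c)$ can have $\Omega(n)$ replacement paths that are halves of detours, and we cannot store them all. Instead we group unstored halves by their source $u$ and failed edge $e$. If a group uses only $O(\log n)$ first edges, their heads are the internal vertices we need, and we store nothing. Otherwise we store $\Theta(\log n)$ paths with different first edges as one *bundle*.

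Section 4 shows that every bundle contains one of $O(\log n)$ special paths of its pair. The special paths change as the graph changes, but a bundle remains a bundle until one of its vertices is deleted. We can therefore count all surviving bundles in the final graph. The algorithm never computes the special paths.

## 4 Replacement Paths with a Common Failure

Let $K=\lfloor\log_2n\rfloor+3$.

**Lemma 4.1.** *In every version of $G$, each pair $(u,c)$ can be assigned at most $K-1$ special $u$-$c$ paths with the following property. For any vertex $u$ and edge $e$, if $K$ paths $\pi_{G-e}(u,c_1),\dots,\pi_{G-e}(u,c_K)$ have distinct first edges, then one of them is special.*

*Proof.* Fix $u$ and take a centroid decomposition of its shortest path tree. Let $W(z)$ be the set of centroids of the components that contain $z$. Then $|W(z)|\le K-2$, and the tree path between any $z$ and $z'$ contains a vertex of $W(z)\cap W(z')$.

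We make $uc$ special. For each $w\in W(c)\setminus\{c\}$ on $uc$, we also make special a shortest $u$-$c$ path that avoids all edges of $uc$ up to and including the one leaving $w$, if such a path exists.

Consider $K$ paths as in the statement. If one of them equals $uc_i$, we are done. Otherwise $e\in uc_i$ for all $i$. The $K$ paths lie in the shortest path tree of $u$ in $G-e$, so any two share only $u$. Hence at most $K-2$ of them meet $W(e^-)\setminus\{u\}$. At most one begins with the first edge of $ue^+$. Choose a path $R$ that does neither, and let $c$ be its last vertex.

By Lemma 2.2, $R=D(u,y)\circ yc$ for some $y$ on $e^+c$. The tree path $e^-c$ contains a vertex $w\in W(e^-)\cap W(c)$. By the choice of $R$, this vertex is not on $yc$, so it comes strictly before $y$. Thus $R$ avoids all edges of $uc$ up to and including the one leaving $w$. These edges include $e$, and $R$ is the unique shortest path avoiding $e$. So $R$ is the special path for $w$. ∎

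Reversing all edges gives the same statement for paths into a common vertex with distinct last edges.

## 5 Decremental DSO

**Theorem 5.1.** *Let $2^L\le2n$. Suppose $G$ has $2^L$ successive versions, each obtained from the previous one by deleting at most one vertex. Let $C$ be a fixed set of at most $2^L$ vertices. With each version we are given the shortest path tables of $G$ and the DSO of Lemma 2.4 for $G-C$. Then the detours of all versions can be computed online in $\tilde O(2^Ln^2)$ total time with high probability.*

The computation for one version is called a *run*. It finds detours one at a time, in increasing order of excess. We assume this order while describing the algorithm, and prove it in Section 5.4.

### 5.1 Guards

A found detour $D(a,b)$ *covers* $e$ for $(u,v)$ if $e\in ab\subseteq uv$. Let $B(u,v)$ be the sequence of uncovered edges of $uv$, in path order. The pair $(u,v)$ is *open* if $B(u,v)$ is nonempty. The triple $(u,v,e)$ is *known* if $e\notin B(u,v)$.

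Let $\theta$ be the smallest excess of a detour not yet found, or $\infty$ if none remains. Lemma 2.2 gives
$$e\in B(u,v)\iff\gamma(u,v,e)\ge\theta.\tag{2}$$

We fill the table $M$ during the run. A cell receives its final value when the first detour in its range is found. Propagating values along the recurrences therefore costs $\tilde O(n^2)$ per run. A triple with $e\in uv$ becomes known when one of its four cells is filled, and its replacement path is then available. So with constant overhead we can ask to be notified when a given triple becomes known.

**Lemma 5.2.**

1. *Let $e\in B(u,v)$. The edges of $B(u,v)$ before $e$ form $B(u,e^-)$, and together with $e$ they form $B(u,e^+)$. Symmetrically, the edges after $e$ form $B(e^+,v)$, and together with $e$ they form $B(e^-,v)$.*
2. *Apart from the first edge of $uv$, the sequence $B(u,v)$ is a suffix of $B(u\oplus1,v)$.*

*Proof.* For part 1, no found detour covers $e$ for $(u,v)$. So each subpath $ab\subseteq uv$ with a found detour lies entirely before or entirely after $e$. For part 2, the detours that count for $(u,v)$ but not for $(u\oplus1,v)$ start at $u$. Together they cover a prefix of $uv$. ∎

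Each run orders the edges by uniformly random priorities. The *guard* of an open pair is the edge of $B(u,v)$ with the highest priority. A *left record* of $(u,v)$ is an edge of $B(u,v)$ whose priority exceeds that of all earlier edges of $B(u,v)$. *Right records* are symmetric.

**Lemma 5.3.** *With high probability, every pair has $O(\log n)$ guards during a run and $O(\log n)$ records at any moment. All guards can be maintained in $\tilde O(n^2)$ time per run, and the records of a pair can be listed in $O(\log n)$ time.*

*Proof.* The successive sequences $B(u,v)$ depend only on the graph. A fixed sequence of at most $n$ edges has $O(\log n)$ records with high probability. The guards of a pair are among the records of $uv$ when its edges are listed in reverse order of being covered. A union bound gives the first claim.

By Lemma 5.2(1), we can list the left records by starting at the guard and repeatedly replacing $e$ with the guard of $(u,e^-)$. Right records are listed symmetrically.

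When a detour is found, notifications identify the pairs whose guard has been covered. Process them in increasing order of $\|uv\|$. For such a pair, follow the right records of $(u\oplus1,v)$ from its guard towards $v$, and stop at the first $e$ for which $(u,v,e)$ is not known. By Lemma 5.2(2), this is the highest-priority edge of $B(u,v)$ other than the first edge of $uv$. We test that first edge separately. Initial guards are computed in the same way. ∎

### 5.2 The Algorithm

Each pair $(u,v)$ has a set $Z(u,v)$ of *midpoints*, which is emptied at the start of every run. Deleted vertices and $u,v$ themselves are ignored as midpoints. The pair also has a heap of *hints* $(\ell,c)$, consisting of a length and a vertex. This heap is kept from one run to the next.

The *bids* of an open pair with current guard $e$ are the following walks, when they exist:

- the edge $(u,v)$, if it is not $e$;
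- $\pi_{G-e}(u,c)\circ\pi_{G-e}(c,v)$, for each $c\in Z(u,v)$ such that $(u,c,e)$ and $(c,v,e)$ are known.

When the guard changes, the bids are withdrawn and computed again. A global queue holds the bids and hints of all open pairs, with each heap represented by its minimum. An entry of length $\ell$ for $(u,v)$ has key $(\ell-|uv|,\|uv\|)$. Keys are compared lexicographically.

A run extracts the smallest entry until the queue is empty.

- **For a hint $(\ell,c)$ of $(u,v)$:** remove it from its heap and add $c$ to $Z(u,v)$.
- **For a bid $Q$ of $(u,v)$:** declare $D(u,v)=Q$, and save the current left and right records of $(u,v)$ with it. If $Q$ has an internal vertex, choose one, $c$, and give $(u,v)$ the hint $(|Q|,c)$. Then update $M$ and the guards.

There are three other sources of midpoints. The set $C_0$ and the subscriptions are defined in Section 5.3.

- **(M1)** When $e$ becomes the guard of $(u,v)$, add the second vertex of $\pi_{G-C-e}(u,v)$, if this path exists.
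- **(M2)** Add every vertex of $C_0$. If $u$ or $v$ is in $C_0$, add all vertices.
- **(M3)** Add every vertex received through a subscription.

Before each extraction, these rules and those of Section 5.3 are applied until no work is pending.

### 5.3 The Level Structure

Let $\lambda=A\ln n$ for a large constant $A$, and let $\tau=32K^2\lambda n$. There are levels $j=L,\dots,1$. Level $j$ receives a set $C_j$ of hubs and produces the set $C_{j-1}$. We put $C_L=C$.

**Phases and prices.** Level $j$ works in *phases* of $2^j$ consecutive runs. It keeps a price $p(z)$ for every vertex. To *raise $z$ by $q$* means to add $q$ to $p(z)$ and, using a fresh coin, put $z$ into $C_{j-1}$ with probability $q$.

At the start of a phase the level forgets its stored paths, empties $C_{j-1}$ and sets all prices to zero. It then raises every vertex by $\min\{1,2^j/n\}$. Phases of different levels are nested, so $C_j$ and $C_{j-1}$ only grow during a phase of level $j$.

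At level $j$ we use the following terms.

- A pair of distinct vertices is *relevant* if at least one of them is in $C_j$.
- A path is *blocked* if it contains a vertex of $C_{j-1}$, possibly as an endpoint.
- A path is *free* if it is neither blocked nor stored.

**Storing a bundle.** A bundle is a set of at most $K$ free paths. We store its paths one by one. For a path $R$ from $a$ to $b$:

1. Enter $(a,b,|R|)$ in a dictionary. By (G), this identifies $R$.
2. For each edge or stored path $R'$ starting at $b$, give the endpoints of $R\circ R'$ the hint $(|R|+|R'|,b)$.
3. For each edge or stored path $R'$ ending at $a$, give the endpoints of $R'\circ R$ the hint $(|R'|+|R|,a)$.

Finally, raise each vertex $z$ of the bundle once, by $\min\{1,p(z)/\tau\}$. Paths stay in the dictionary until the phase ends, even if one of their vertices is deleted.

**Offers.** We describe the left version of the remaining rules. The right version is obtained by reversing all edges, and both are applied.

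Each relevant pair $(u,c)$ is examined at the start of every run, or at the moment it becomes relevant. If $uc$ is free, store it as a bundle of one path. Then walk backwards along $uc$ from $c$, stopping before the first vertex of $C_{j-1}$.

For each visited vertex $y\ne u$, do the following once $D(u,y)$ has been found, which may be immediately. For every saved left record $e$ of $D(u,y)$, test whether $\gamma(u,c,e)=\delta(u,y)$. This triple is known, since $D(u,y)$ covers $e$. If equality holds, *offer* the path
$$D(u,y)\circ yc=\pi_{G-e}(u,c)$$
to the *left box* $(u,e)$ of this level.

**Boxes.** Boxes are emptied at the start of every run. A left box holds at most $K-1$ lists of paths. The paths in one list have the same second vertex, which is the *label* of the list. An offered path that is not free is ignored. A free path $R$ is treated as follows.

1. If a list is labelled with the second vertex of $R$, append $R$ to it and stop.
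2. Otherwise, remove paths that are not free from the front of each list. Close any list that becomes empty.
3. If $K-1$ lists remain, store their front paths together with $R$ as one bundle. If fewer remain, open a new list containing $R$.

**Subscriptions.** When $e$ becomes the guard of $(u,v)$, this pair subscribes at every level to the left boxes $(u,e')$. Here $e'$ ranges over all guards of $(u,e^+)$ in this run, with future guards included as they appear. A subscriber receives the labels of the lists open at that time and of all lists opened later in the run. By Lemma 5.3, each pair has $O(\log^3n)$ subscriptions per run.

### 5.4 Correctness

Suppose the detours found so far are correct and are those of smallest excess. Let $Q=D(u,v)$ be the next one. By (2), the pair $(u,v)$ is open, and its guard $e$ has $\gamma(u,v,e)\ge\mathrm{ex}(Q)$. Since $Q$ avoids $e$, we have $Q=\pi_{G-e}(u,v)$.

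By (1) and (2), the triples $(u,c,e)$ and $(c,v,e)$ are known for every internal vertex $c$ of $Q$. Hence $Q$ is a bid as soon as $Z(u,v)$ contains one of its internal vertices.

**Lemma 5.4.** *In this situation, let $c$ be an internal vertex of $Q$. Suppose that at level $j$ the path $Q$ is not blocked and the pair $(u,c)$ is relevant. Then $Q[u,c]$ is stored at level $j$, or $Q$ is a bid. The same holds for $Q[c,v]$ if $(c,v)$ is relevant.*

*Proof.* The path $R=Q[u,c]=\pi_{G-e}(u,c)$ has been unblocked throughout the phase. If $R=uc$, it was stored no later than the examination of $(u,c)$.

Otherwise $e\in uc$. Both $uc$ and $uv$ then begin with $ue^+$, so $R$ does not begin with the first edge of $uc$. By Lemma 2.2, $R=D(u,y)\circ yc$ with $e\in uy$, and
$$\gamma(u,y,e)=\gamma(u,c,e)=\delta(u,y)<\mathrm{ex}(Q).$$
So $D(u,y)$ has already been found.

Consider the moment just before it was found. By (2), $e$ belonged to both $B(u,y)$ and $B(u,c)$. By Lemma 5.2(1), $B(u,e^+)$ was a prefix of both. Let $e'$ be the guard of $(u,e^+)$ at that moment. Then $e'$ is a saved left record of $D(u,y)$. Also $\gamma(u,c,e')\ge\delta(u,y)$ by (2), and equality holds because $D(u,y)$ covers $e'$.

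The backward walk from $c$ reached $y$, since $yc$ is part of $Q$. Thus $R$ was offered to the left box $(u,e')$, to which $(u,v)$ subscribes. If $R$ is not stored, it has been free ever since, so its list is still open. Then $(u,v)$ has received the label of that list, which is an internal vertex of $Q$. The claim for $Q[c,v]$ is symmetric. ∎

Call a hint of $(u,v)$ *good for $Q$* if it is $(|Q|,c)$ for an internal vertex $c$ of $Q$.

**Lemma 5.5.** *The following hold before every extraction and at the end of every run.*

1. *The detours found so far are correct and are those of smallest excess.*
2. *If a detour remains and $Q=D(u,v)$ is the next one, then the queue contains the bid $Q$ or a good hint for $Q$.*

*In particular, every run finds all detours.*

*Proof.* We use induction over all runs and all steps. Part 1 holds at the start of each run.

*Part 1 implies part 2.* If $Q$ is a single edge, it is a bid. Otherwise it is a bid by (M1) if it avoids $C$, and by (M2) if it meets $C_0$. In the remaining case there is a level $j$ such that $Q$ meets $C_j$ and avoids $C_{j-1}$. Split $Q$ at a vertex $c$ chosen as follows.

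- If $Q$ has an internal vertex in $C_j$, take that vertex.
- Otherwise, if $u\in C_j$, take the last internal vertex.
- Otherwise $v\in C_j$, and we take the first internal vertex.

Either both halves join relevant pairs, or one does and the other is an edge. Suppose $Q$ is not a bid. By Lemma 5.4, each half that joins a relevant pair is stored at level $j$. So a good hint for $Q$ was created at some time.

Take the good hint created most recently. It was not extracted in the present run, since $Q$ would then be a bid. Suppose it was extracted in an earlier run, on a version $G'$, when $(u,v)$ had guard $f$. By the monotonicity of $\rho$,
$$|\pi_{G'-f}(u,v)|\le\rho_{G'}(u,v)\le\rho_G(u,v)=|Q|.$$
Let $D_{G'}(a,b)$ be the detour within $\pi_{G'-f}(u,v)$. It had not yet been found, because $f$ was uncovered. Its key $(\delta(a,b),\|ab\|)$ in $G'$ was at most the key of the hint.

On the other hand, by part 2 at that time, the extracted key was at most the key of every detour not yet found. So the two keys were equal. This forces $(a,b)=(u,v)$ and $|D_{G'}(u,v)|=|Q|$, and hence $D_{G'}(u,v)=Q$ by (G). That run then found $Q$ and created another good hint, a contradiction. The hint is therefore still in the queue.

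*An extraction preserves part 1.* Extracting a hint declares nothing. A bid of an open pair $(u',v')$ avoids its guard, so by (2) its excess is at least $\theta$. In particular, there are no bids when no detour remains.

Otherwise let $Q=D(u,v)$ be the next detour. By part 2, an extracted bid has key at most $(\theta,\|uv\|)$, so its excess is exactly $\theta$. Only $Q$ has excess $\theta$ among the detours, so Lemma 2.2 gives $uv\subseteq u'v'$. The second coordinate of the key now gives $(u',v')=(u,v)$. By uniqueness, the bid is $Q$. ∎

### 5.5 Time Analysis

Write $p(X)$ for the total price of the vertices of $X$. In $p(V)$ and $|C_j|$ we continue to count vertices after they are deleted.

**Lemma 5.6.** *With high probability, the following hold at every level $j$ at all times.*

1. *Every unblocked replacement path $P$ has $p(P)\le\lambda$.*
2. *$|C_{j-1}|\le2(p(V)+\lambda)$.*

*Proof.* Fix a phase and a path $P$, and expose the coins one at a time. Since $e^q(1-q)\le1$ and $(1+q)e^{-q}\le1$, both
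$$e^{p(P)}\cdot\mathbf 1[P\text{ is unblocked}]\qquad\text{and}\qquad 2^{|C_{j-1}|}e^{-p(V)}$$
are nonnegative supermartingales that start at $1$. The probability that either one ever exceeds $e^\lambda$ is at most $2e^{-\lambda}$. The replacement paths of all versions form a family of polynomial size that does not depend on the coins. Take a union bound. ∎

From now on we assume the conclusions of Lemmas 5.3 and 5.6.

**Lemma 5.7.** *In each phase of level $j$, every vertex belongs to $O(\tau\log n)$ bundles, and $\tilde O(2^jn)$ bundles are stored. For all $0\le j\le L$, we have $|C_j|=O(2^j\log^3n)$.*

*Proof.* Just before a bundle is stored, each of its vertices has price at most $\lambda\le\tau$. Storing the bundle multiplies that price by $1+1/\tau\ge2^{1/\tau}$. Prices start at $1/n$ or more. So a vertex belongs to at most $b=1+\tau\log_2(\lambda n)$ bundles.

Let $\beta$ be the number of bundles in the phase, and let $G$ be its last version. At most $2^jb$ bundles contain a deleted vertex. In any other bundle, each path is still a shortest path of $G$ or of the same $G-e$. Such a bundle is a single shortest path, or satisfies the hypothesis of Lemma 4.1 or of its reversed form. In each case it contains a special path of $G$ for a relevant pair.

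There are at most $2n|C_j|$ relevant pairs, and each has at most $2K$ special paths in the two forms. No path is stored twice in a phase. Hence
$$\beta\le4Kn|C_j|+2^jb.\tag{3}$$

Each bundle increases $p(V)$ by at most $K\lambda/\tau$, so $p(V)\le2^j+\beta K\lambda/\tau$. Combining this with (3), Lemma 5.6(2) and $\tau=32K^2\lambda n$ gives
$$|C_{j-1}|\le\tfrac14|C_j|+\mu2^j,\qquad\text{where }1\le\mu=O(\log^3n).$$
Since $|C_L|\le2^L$, downward induction gives $|C_j|\le4\mu2^j$. Then (3) gives $\beta=\tilde O(2^jn)$. ∎

*Proof of Theorem 5.1.* Correctness is Lemma 5.5. Level $j$ has $2^{L-j}$ phases. By Lemma 5.7, all levels together store $\tilde O(2^Ln)$ paths and create $\tilde O(2^L)$ hubs. We charge all work at the rates of $\tilde O(n^2)$ per run, $\tilde O(n)$ per stored path and $\tilde O(n^2)$ per new hub.

**Representing paths.** A found detour is an edge, or a concatenation of at most six shortest paths and earlier detours. A shortest path consists of its first edge and another shortest path. These relations form an acyclic graph of size $O(n^2)$, from which any of these paths can be listed in $O(n)$ time. We keep the first and last edge with each path.

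Each level marks the nodes whose paths are blocked, propagating marks whenever $C_{j-1}$ grows. This costs $O(n^2)$ per level and run. Testing whether an offered path is free then takes $\tilde O(1)$ time.

**Hints.** By Lemma 5.7, only $\tilde O(n)$ stored paths of a level start or end at any one vertex. Each stored path therefore creates $\tilde O(n)$ hints. A run creates at most $n^2$ further hints. Every hint is extracted at most once.

**Offers.** The vertices visited by a backward walk form an unblocked shortest path. By Lemma 5.6(1), there are $O(\lambda n/2^j)$ of them. Level $j$ has $\tilde O(2^jn)$ relevant pairs, so it makes $\tilde O(n^2)$ offers per run. Apart from storing bundles and sending labels, each offer takes $\tilde O(1)$ amortized time.

**Labels.** In a run, a box opens at most $K-1$ more lists than it closes. So a subscriber receives $O(K)$ labels, plus one for each list that the box closes. The first part totals $\tilde O(n^2)$ per run.

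Charge each closing to the event that made the last free path of that list cease to be free. The list was open when this event occurred. There are two kinds of event.

- A path $R$ is stored. It lies in at most one list per box, and only in left boxes of its first vertex and right boxes of its last vertex. These boxes have $\tilde O(n)$ subscriptions in total.
- A vertex enters $C_{j-1}$. This affects fewer than $K$ lists per box, and all boxes together have $\tilde O(n^2)$ subscriptions.

Both charges are within the stated rates.

**Midpoints and bids.** Rules (M1) and (M2) add $\tilde O(n^2)$ midpoints per run, since $|C_0|=\tilde O(1)$. Every other midpoint comes from a hint or a label. A midpoint needs two notifications and at most one bid for each of the $O(\log n)$ guards of its pair. It therefore costs $\tilde O(1)$.

The table $M$ and the guards cost $\tilde O(n^2)$ per run. The total is $\tilde O(2^Ln^2)$. ∎

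## 6 Fully Dynamic DSO

We add insertions by the binary counter reduction that Thorup [17] used for dynamic APSP. A reinserted vertex counts as a new vertex.

*Proof of Theorem 1.1.* Let $h=\lceil\log_2n\rceil$. After update $t$, for $0\le i\le h$, let $G_i$ be the subgraph induced by the current vertices that were inserted by time $2^i\lfloor t/2^i\rfloor$. Let $G_{h+1}$ be empty. Then $G_0$ is the current graph.

Each vertex enters and leaves $G_i$ at most once. So one copy of Theorem 2.3 for each $i$ supplies all shortest path tables in $\tilde O(Tn^2)$ total time.

Consider a period of $2^i$ time steps that begins at a multiple of $2^i$. During this period $G_i$ only loses vertices, and $G_{i+1}=G_i-C$ for a fixed set $C$ of at most $2^i$ vertices. For $i=h$ this holds because $2^h\ge n$. We use one instance of Theorem 5.1, with $L=i$, for each period.

After an update we process $i=h,\dots,0$ in this order. The DSO of $G_{i+1}$ is then available for the run on $G_i$, and Lemma 2.4 turns the result into the DSO of $G_i$. Queries are answered by the DSO of $G_0$.

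The graph $G_i$ is empty before time $2^i$. So it needs at most $T/2^i$ instances, each costing $\tilde O(2^in^2)$. The total time is $\tilde O(Tn^2)$. An instance uses no more space than time, which gives $\tilde O(n^3)$ space. ∎

*Proof of Corollary 1.2.* A simple $u$-$v$ path other than $uv$ misses an edge of $uv$. By Lemma 2.2, the excess $\sigma(u,v)$ of the second shortest simple path is therefore the minimum of $\delta(a,b)$ over $ab\subseteq uv$. With $\sigma(u,u)=\infty$, all these values follow in $O(n^2)$ time from
$$\sigma(u,v)=\min\{\delta(u,v),\ \sigma(u\oplus1,v),\ \sigma(u,v\ominus1)\}.$$
By (2), the last guard of $(u,v)$ in a run maximizes $\gamma(u,v,\cdot)$. One DSO query then gives $\rho(u,v)$. ∎
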